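\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}

\title{\Large Minimizing Active Processor Time Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the following online scheduling problem. Jobs arrive over time, each with an integer length and a window of slots, and may be preempted at slot boundaries. The machine pays one unit of energy for each slot in which it runs any job. The benchmark is the best offline schedule that runs at most $B$ jobs per slot. No online algorithm can always meet the deadlines with capacity $B\ge2$, so the algorithm is given capacity $cB$.

We show that the best possible competitive ratio is $1+2^{-\Theta(c)}$ as $c$ grows, uniformly in $B\ge 2$. The algorithm is deterministic, and the lower bound holds even with randomization. For unit jobs, capacity $2B$ is enough to match the offline optimum exactly, while capacity $2B-2$ forces ratio $2$. We also let the energy of an active slot be a fixed charge plus an arbitrary nondecreasing convex function of its load. Here we obtain a constant ratio with a constant factor of extra capacity, and neither constant depends on the function. For a polynomial power function no extra capacity is needed.
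\end{abstract}

\section{Introduction}

A memory bank or a batch processor draws about the same power whether it serves one job or many. Chang, Gabow and Khuller~\cite{CGK} captured this in the \emph{active time} model, where the goal is to meet all deadlines while switching the machine on in as few slots as possible. Their algorithms see the whole input in advance. They closed by asking about jobs that become known only when they are released, and they also suggested letting the energy of a slot depend on its load. This paper treats both questions.

More formally, time consists of slots $1,2,\dots$. Job $j$ has a window $I_j=[r_j,d_j]$ of slots, an integer length $p_j\ge1$, and \emph{slack} $s_j=|I_j|-p_j\ge0$. A schedule runs each job $j$ in $p_j$ distinct slots of $I_j$. The \emph{load} of a slot is the number of jobs run in it, and the slot is \emph{active} if its load is positive. An input is \emph{$B$-feasible} if it has a schedule with all loads at most $B$, and $\OPT$ is the least number of active slots in such a schedule. We write $P=\sum_jp_j$, so $P\le B\cdot\OPT$.

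An online algorithm knows $B$ and learns job $j$ at the start of slot $r_j$. It has \emph{capacity} $C$ if it completes every $B$-feasible input with loads at most $C$. It has \emph{ratio} $\rho$ if it uses at most $\rho\cdot\OPT$ active slots. Extra capacity is unavoidable: for $B\ge2$ no online algorithm has capacity $B$, whatever its ratio~\cite{DM}.

The two goals conflict. To save slots an algorithm must postpone work, and postponed work collides with later arrivals. When it does switch on, it must choose which jobs to run without knowing how many more active slots their windows will contain. We determine the resulting trade-off up to the constant in the exponent.

\medskip
\noindent{\bf Main Results:}
\begin{enumerate}
\item For jobs of arbitrary length and every integer $i\ge1$, there is a deterministic online algorithm with capacity $(36+236i)B$ and ratio $1+2^{-i}$. Capacity $29B$ already gives ratio $2$ (Section~\ref{sec:upper}).

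\item For all integers $B\ge2$ and $c\ge1$, every online algorithm with capacity $cB$ has ratio at least $1+2^{-6c-1}$, even if it is randomized (Section~\ref{sec:lower}). So ratio $1+\varepsilon$ requires capacity $\Theta(B\log(1/\varepsilon))$ as $\varepsilon\to0$.

\item For unit jobs, capacity $2B$ gives ratio exactly $1$, and capacity $2B-2$ forces ratio at least $2$ (Section~\ref{sec:lazy}).

\item Suppose a slot of load $x$ costs $g(x)$, where $g(0)=0$ and $g$ is nondecreasing, unbounded and convex on $x\ge1$. Then an online algorithm achieves loads $L_t$ with
$\sum_t g(\lceil L_t/175\rceil)\le14\,\OPT_g$, where $\OPT_g$ is the least offline energy (Section~\ref{sec:energy}).
\end{enumerate}

Results 1 and 4 need a subroutine that meets all deadlines online with capacity $O(B)$, regardless of energy. The best published bound we know is $O(B\log\log B)$, so Section~\ref{sec:mm} gives one with capacity $19B$. All our algorithms take time polynomial in the number of jobs and slots. We have not optimized the constants.

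\subsection{Related Work}

Offline, the problem is solvable in polynomial time for unit jobs~\cite{CGK} and is $NP$-complete for arbitrary lengths~\cite{SP}. There are $2$-approximations~\cite{CKM,KK}, and a $9/5$-approximation for nested windows~\cite{Cao}. Albers and van der Heijden~\cite{AH} study throughput under a budget of active slots. Our rule for opening slots is an online relative of the Lazy Activation algorithm of~\cite{CGK} and of the left-to-right greedy algorithm of Kumar and Khuller~\cite{KK}.

Meeting deadlines online with little capacity is the \emph{machine minimization} problem of Phillips, Stein, Torng and Wein~\cite{PSTW}. Chen, Megow and Schewior~\cite{CMS} achieved capacity $O(B\log B)$, and $O(B)$ for laminar or agreeable windows. Azar and Cohen~\cite{AC} improved the general bound, and Im, Moseley, Pruhs and Stein~\cite{IMPS} reached $O(B\log\log B)$. From~\cite{CMS} we take the separation of loose and tight jobs, the ordering by release time, and the idea of dividing a job's slack among load levels. Our subroutine differs in charging that slack against the offline optimum of the later jobs. Lemmas~\ref{lem:expand} and~\ref{lem:slack} are versions of a known slack reduction~\cite{CMS2,Bid}.

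Two other online energy models are close to ours. Bidlingmaier~\cite{Bid} charges each processor separately for running and for waking up. He relates that problem to machine minimization and obtains ratio $O(\log\log B)$. Calinescu et al.~\cite{CCDKZ} give a constant ratio for equal-length jobs on batch machines of several sizes and costs. Neither result bounds the active time of a single machine of limited capacity.

\section{Lazy Activation Online}
\label{sec:lazy}

We first choose a set $A$ of \emph{open} slots, without deciding which jobs run in them. A slot is opened only when there is evidence that every offline schedule is ahead of us.

\subsection{Formal Description}

Let $a(r,t)=|A\cap[r,t]|$. The \emph{residue} of a released job $j$ at slot $t$ is $(p_j-a(r_j,t-1))^+$, where $y^+=\max\{y,0\}$. This is what would be left of $j$ had it run in every earlier open slot since its release. Slot $t$ is \emph{closed} if both of the following tests pass, and open otherwise.
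\begin{description}
\item[(T1)] The residues of the released jobs can be scheduled within their windows, in slots after $t$, with loads at most $B$.
\item[(T2)] For all $r\le t\le d$, the jobs released in $[r,t]$ with deadline at most $d$ have total length at most $B\,(a(r,t-1)+d-t)$.
\end{description}

\subsection{Analysis of the Rule}

\begin{lemma}\label{lem:count}
$|A|\le\OPT$.
\end{lemma}
\begin{proof}
Let $O$ be the set of active slots of an optimal schedule. Suppose $t$ is the first slot with $a(1,t)>|O\cap[1,t]|$. Then $t$ is open and $a(1,t-1)=|O\cap[1,t]|$. For $r\le t$ we have $a(1,r-1)\le|O\cap[1,r-1]|$, and subtracting gives
\[ |O\cap[r,t]|\le a(r,t-1). \]
So after slot $t$ the optimal schedule still has at least the residue of every released job to run, and (T1) passes. It has at most $a(r,t-1)+d-t$ active slots in $[r,d]$, so (T2) passes. Hence $t$ is closed, a contradiction.
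\end{proof}

\begin{lemma}\label{lem:room}
(i) Every job has $a(r_j,d_j)\ge p_j$.

(ii) The jobs with windows inside $[r,d]$ have total length at most $2B\cdot a(r,d)$.
\end{lemma}
\begin{proof}
(i) This is clear if all of $I_j$ is open. Otherwise let $t$ be its last closed slot. By (T1), $p_j-a(r_j,t-1)\le d_j-t=a(t+1,d_j)$.

(ii) If all of $[r,d]$ is open, this follows from $B$-feasibility. Otherwise let $t$ be its last closed slot, so $a(r,d)=a(r,t-1)+d-t$. By (T2), the jobs released by slot $t$ contribute at most $B\cdot a(r,d)$. By $B$-feasibility, the later ones contribute at most $B(d-t)$.
\end{proof}

\subsection{Unit Jobs}

Order the jobs by deadline, breaking ties by order of arrival, and denote this order by $\prec$. Earliest Deadline First (EDF) runs the $\prec$-first unfinished jobs.

\begin{theorem}
For unit jobs, EDF with capacity $2B$ in the open slots has ratio $1$. For $B\ge2$, every algorithm with capacity $2B-2$ has ratio at least $2$.
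\end{theorem}
\begin{proof}
Let $k$ be the $\prec$-first job that EDF misses. Call an open slot full if it runs $2B$ jobs $j\prec k$. Every open slot of $I_k$ is full. Let $r-1$ be the last open slot up to $d_k$ that is not full, taking $r=1$ if there is none. Job $k$ and the jobs run in $[r,d_k]$ have windows inside $[r,d_k]$. There are more than $2B\cdot a(r,d_k)$ of them, contradicting Lemma~\ref{lem:room}(ii). The ratio follows from Lemma~\ref{lem:count}.

For the lower bound release $B-1$ jobs with window $[1,2]$. The algorithm must be active in slot $1$, since $B$ more jobs with window $[2,2]$ might follow. Now release just one such job. The algorithm is active twice, and $\OPT=1$.
\end{proof}

\section{Meeting Deadlines with Capacity $O(B)$}
\label{sec:mm}

This section ignores energy and proves the following.

\begin{theorem}\label{thm:mm}
There is a deterministic online algorithm $\mathcal M$ with capacity $19B$.
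\end{theorem}

Call a job \emph{loose} if $p_j\le|I_j|/2$, and \emph{tight} otherwise. Chen, Megow and Schewior~\cite{CMS} show that EDF on $B/(1-\alpha)^2$ processors completes every $B$-feasible input in which all jobs have $p_j\le\alpha|I_j|$. With integer data EDF preempts only at slot boundaries. So the loose jobs can be run separately with capacity $4B$. It remains to run the tight jobs with capacity $15B$.

\subsection{Reducing the Slack}

For a finite set $T$ of slots, the \emph{forced work} is
\[ w(T)=\sum_j(|T\cap I_j|-s_j)^+ . \]
Every schedule does at least $w(T)$ units of work in $T$. By the max-flow min-cut theorem, an input is $B$-feasible exactly when $w(T)\le B|T|$ for all $T$ (see~\cite{CMS}). We also use the fact that a minimal family of intervals with a given union covers no slot more than twice.

\begin{lemma}\label{lem:expand}
For every finite set $T$ of slots and integer $h\ge1$ there is a set $T^+$ such that $|T^+|\le2h|T|$, and $|T^+\cap I|\ge\min\{|I|,\,h|T\cap I|\}$ for every interval $I$.
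\end{lemma}
\begin{proof}
Let $T^+$ be the union of all intervals $J$ with $h|T\cap J|\ge|J|$. It contains $T$, and a minimal subfamily with the same union shows that $|T^+|\le2h|T|$. Suppose $I\not\subseteq T^+$. Each maximal run $R$ of $T^+\cap I$ has a neighboring slot outside $T^+$. The interval formed by $R$ and this slot does not qualify, so $h|T\cap R|\le|R|$. Sum over the runs.
\end{proof}

For the rest of this section all jobs are tight. Let $\sigma_j=s_j/3$ and $m=5B$.

\begin{lemma}\label{lem:slack}
$\sum_j(|T\cap I_j|-\sigma_j)^+\le m|T|$ for every $T$.
\end{lemma}
\begin{proof}
Take $T^+$ with $h=3$. We claim that
\[ (|T\cap I_j|-\sigma_j)^+\le(|T\cap I_j|-s_j)^++\tfrac23(|T^+\cap I_j|-s_j)^+ . \]
If $I_j\subseteq T^+$, the last term is $\frac23p_j\ge\frac23s_j=s_j-\sigma_j$. Otherwise $|T^+\cap I_j|\ge3|T\cap I_j|$, and the last term alone suffices. Summing gives at most $B|T|+\frac23B\cdot6|T|$.
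\end{proof}

\subsection{The Algorithm for Tight Jobs}

Number the jobs in order of arrival. For $x=0,\dots,m$ let
\[ \varphi_x(T,G)=\sum_{j\in G}(|T\cap I_j|-\sigma_j)-x|T|, \]
\[ F_k(t,x)=\max\{\varphi_x(T,G):\ T\subseteq[1,t],\ G\subseteq\{k,k+1,\dots\}\}. \]
Informally, $F_k(t,x)$ is the work of jobs $k,k+1,\dots$ that must overflow capacity $x$ by slot $t$. Jobs released after $t$ do not affect it, so it can be computed at slot $t$, by a minimum cut. Lemma~\ref{lem:slack} gives $F_k(t,m)=0$. At the current slot $t$ put
\[ D_k(x)=F_k(t,x)-F_k(t-1,x)\ge0,\qquad H_k=\sum_{x=0}^{m-1}\min\{D_k(x),m\}. \]
Job $k$ is \emph{mature} at $t$ if $t\in I_k$ and $t-r_k\ge\sigma_k$. The algorithm runs an unfinished job $k$ exactly when it is mature and
\begin{equation}\label{eq:rule}
D_k(0)\le m\quad\text{or}\quad H_k-H_{k+1}\ge m/2 .
\end{equation}

\begin{lemma}\label{lem:mono}
If $k\le k'$ and $x\le x'$ then $D_{k'}(x')\le D_k(x)$.
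\end{lemma}
\begin{proof}
Let $(T',G')$ attain $F_{k'}(t,x')$ and let $(T,G)$ attain $F_k(t-1,x)$. Then
\[ \varphi_{x'}(T',G')+\varphi_x(T,G)\le\varphi_x(T\cup T',G\cup G')+\varphi_{x'}(T\cap T',G\cap G'). \]
Indeed, each job-slot pair is counted at least as often on the right, the $\sigma_j$ terms agree, and the remaining terms differ by $(x'-x)|T'\setminus T|\ge0$. The right side is at most $F_k(t,x)+F_{k'}(t-1,x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mm}]
We first bound the load. Since $F_k(t,0)=\sum_{j\ge k}(|I_j\cap[1,t]|-\sigma_j)^+$, each mature job $j\ge k$ contributes $1$ to $D_k(0)$. So at most $m$ mature jobs pass the first test in~\eqref{eq:rule}. By Lemma~\ref{lem:mono}, $H_k$ is nonincreasing in $k$, and it lies in $[0,m^2]$. So at most $2m$ jobs pass the second test. The load is at most $3m=15B$.

Now fix a job $k$, and let $r_k-1\le t\le d_k$ and $1\le x\le m$. No job $j\ge k$ is released before $r_k$, so in the definition of $F_k(t,x)$ we may assume $T\subseteq[r_k,t]\subseteq I_k$. Putting $k$ into $G$ then adds exactly $|T|-\sigma_k$. Hence
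\[ F_k(t,x)=\max\{F_{k+1}(t,x),\ F_{k+1}(t,x-1)-\sigma_k\}. \]
Define
\[ u(t,x)=F_{k+1}(t,x-1)-F_k(t,x)=\min\{F_{k+1}(t,x-1)-F_{k+1}(t,x),\ \sigma_k\}. \]
The last expression lies in $[0,\sigma_k]$ and is nondecreasing in $t$ by Lemma~\ref{lem:mono}. So its increment in slot $t$, which equals $D_{k+1}(x-1)-D_k(x)$, is nonnegative.

Suppose $k$ is mature at $t$ and fails both tests. Truncating two numbers at $m$ cannot increase the gap between them. Using $D_k(0)>m$ and $D_k(m)=0$, we see that $\sum_{x=1}^mu(t,x)$ increases in this slot by at least
\[ \sum_{x=1}^m\bigl(\min\{D_{k+1}(x-1),m\}-\min\{D_k(x),m\}\bigr)=H_{k+1}-H_k+m>m/2 . \]
The sum of the $u(t,x)$ stays in $[0,m\sigma_k]$, so this happens at most $2\sigma_k$ times. Job $k$ is immature in fewer than $\sigma_k+1$ slots of its window. It therefore waits in fewer than $s_k+1$ slots, and it finishes on time.
\end{proof}

\section{Jobs of Arbitrary Length}
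\label{sec:upper}

\begin{theorem}\label{thm:upper}
For every integer $q\ge1$ there is a deterministic online algorithm with capacity $28B+q$ and ratio $1+B/q$. If $q=(8+236i)B$ for an integer $i\ge1$, its ratio is at most $1+2^{-i}$.
\end{theorem}

The algorithm simulates a \emph{reference schedule} that uses only open slots and has no limit on its load. We design this schedule so that high loads are exponentially rare. The real machine follows it as far as capacity permits, and pays for extra slots to catch up. While it is behind, $\mathcal M$ protects the deadlines.

\subsection{The Reference Schedule}

A job whose window has few open slots must run in most of them, but we do not know in advance which jobs these are. So each job runs in every open slot from its release until it either finishes or is \emph{demoted}. Demoted jobs are run by EDF with capacity $8B$ in the open slots.

An undemoted job $k$ is \emph{young} if it has so far run fewer than $p_k/2$ times. Only young jobs can be demoted. In an open slot $t$ we examine the young jobs in $\prec$-order. When we reach $k$, let $Y_k$ be the set of jobs $j\prec k$ that have run as young jobs in some slot of $[r_k,t]$, including $t$ itself. If
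\[ \sum_{j\in Y_k}p_j>16B\,p_k, \]
then $k$ is demoted at once. Otherwise it runs in slot $t$ as a young job.

\begin{lemma}\label{lem:demote}
Every demoted job $k$ has $a(r_k,d_k)\ge4p_k$.
\end{lemma}
\begin{proof}
Consider $Y_k$ at the time of demotion. Each $j\in Y_k$ has $d_j\le d_k$, and has a slot $t_j\ge r_k$ with $a(r_j,t_j-1)<p_j/2$.

Suppose some $j\in Y_k$ has $p_j\ge8p_k$. By Lemma~\ref{lem:room}(i), $a(t_j,d_j)>p_j/2\ge4p_k$, and we are done.

Otherwise let $r$ be the earliest release time in $Y_k\cup\{k\}$. Then $a(r,r_k-1)<4p_k$, and Lemma~\ref{lem:room}(ii) gives
\[ 16B\,p_k<\sum_{j\in Y_k}p_j\le2B\,(4p_k+a(r_k,d_k)). \qedhere \]
\end{proof}

\begin{lemma}\label{lem:ref}
The reference schedule completes every job on time. At any closed slot $t$, its remaining work on the released jobs can be scheduled after $t$ with loads at most $9B$.
\end{lemma}
\begin{proof}
Jobs that are never demoted finish by Lemma~\ref{lem:room}(i). For the others, delete the closed slots and renumber the open ones. Now any $L$ consecutive slots contain windows of jobs of total length at most $2BL$. Each demoted job $j$ has a window of at least $4p_j$ slots.

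Let $k$ be the $\prec$-first job that misses its deadline $d$. Consider only jobs $j\preceq k$ that are demoted at some point. Call a slot full if EDF runs $8B$ of them. In any other slot all such released and unfinished jobs run, whether or not they have been demoted yet. So more than half of the window of $k$ is full.

Let $s$ be the first slot such that at least half of $[s,d]$ is full, and let $L=d-s+1$. Suppose EDF runs one of our jobs $j$ in $[s,d]$, and $j$ is released at $r<s$. By the choice of $s$, fewer than half of the slots of $[r,s-1]$ are full, so $p_j>(s-r)/2$. Also $4p_j\le L+s-r$. Hence $s-r<L$. Thus the windows of all our jobs run by EDF in $[s,d]$ lie within $2L-1$ consecutive slots, and their total length is less than $4BL$. But the full slots of $[s,d]$ hold at least $4BL$ units, a contradiction.

For the second claim, the remaining work of the undemoted jobs is their residues, which fit in capacity $B$ by (T1). The jobs released by slot $t$ form a $B$-feasible input on their own. Applying the first claim to this input shows that the demoted jobs can be finished with capacity $8B$.
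\end{proof}

\subsection{High Loads Are Rare}

The next lemma is a discrete inequality of John--Nirenberg type~\cite{JN}.

\begin{lemma}\label{lem:tail}
Consider a totally ordered set of jobs, where job $j$ has a set $X_j$ of at most $p_j$ slots. Suppose that for every $k$, the jobs $j$ before $k$ with $X_j\cap X_k\ne\emptyset$ have total length at most $Kp_k$, where $K\ge1$. Let $n_t$ be the number of sets $X_j$ containing $t$. Then for every integer $i\ge1$,
\[ \sum_{t:\,n_t>2Ki}\frac{n_t}{2Ki}\le\frac{P}{K(2^i-1)} . \]
\end{lemma}
\begin{proof}
For $h\ge0$, the sum $\sum_t\binom{n_t}{h+1}$ counts increasing sequences $j_0,\dots,j_h$ together with a slot common to their sets. Consecutive sets in such a sequence intersect, and there are at most $p_{j_0}$ choices of slot. Summing over $j_0$ gives at most $Kp_{j_1}$, summing next over $j_1$ gives at most $K^2p_{j_2}$, and so on. So $\sum_t\binom{n_t}{h+1}\le K^hP$. With $z=1/(2K)$,
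\[ \sum_t\bigl((1+z)^{n_t}-1\bigr)\le\sum_{h\ge0}z^{h+1}K^hP=P/K . \]
The function $(1+z)^n-1$ is convex in $n$, vanishes at $0$, and is at least $2^i-1$ at $n=2Ki$. So it is at least $(2^i-1)\,n/(2Ki)$ for $n\ge2Ki$.
\end{proof}

Let $R_t$ be the load of the reference schedule in slot $t$.

\begin{lemma}\label{lem:rare}
If $q=(8+236i)B$ then $\sum_{t:\,R_t>q}R_t/q\le2^{-i}\,\OPT$.
\end{lemma}
\begin{proof}
Let $y_t$ be the number of jobs that run as young jobs in slot $t$. Let $v_t$ be the number of \emph{survivors} that run in slot $t$, where a survivor is a job that is never demoted. Then $R_t\le8B+y_t+v_t$.

By the demotion rule, Lemma~\ref{lem:tail} applies to $y_t$ with $K=16B$. Here the order is $\prec$, and $X_j$ is the set of slots in which $j$ runs as a young job.

We claim that it applies to $v_t$ with $K=102B$. Order the survivors by length, and let $X_j$ be the $p_j$ consecutive open slots in which $j$ runs. Fix a survivor $k$, and let $C$ be the set of survivors $j$ with $p_j\le p_k$ and $X_j\cap X_k\ne\emptyset$. These sets $X_j$ lie within $3p_k$ consecutive open slots. Repeatedly pick the $\prec$-last job $j$ of $C$, and delete it along with every job that ran as a young job in a slot where $j$ did. By the demotion rule this deletes total length at most $(16B+1)p_j\le17Bp_j$. The picked jobs are young in disjoint sets of slots, each for at least half its length. So their total length is at most $6p_k$, and $C$ has total length at most $102Bp_k$. This proves the claim.

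Since $q=8B+32Bi+204Bi$,
\[ \frac{R_t}{q}\le\max\Bigl\{1,\ \frac{y_t}{32Bi},\ \frac{v_t}{204Bi}\Bigr\}. \]
When $R_t>q$, the maximum exceeds $1$ and is attained by one of the last two terms. So the sum in question is at most
\[ \Bigl(\frac1{16}+\frac1{102}\Bigr)\frac{P}{B(2^i-1)}\le2^{-i}\,\OPT. \qedhere \]
\end{proof}

\subsection{Formal Algorithm Description}

The \emph{lag} of a job is the positive part of the number of times the reference schedule has run it, minus the number of times the machine has. The algorithm keeps a fixed plan $\Pi$, initially empty, and a simulated copy of $\mathcal M$. In slot $t$ it does the following.
\begin{enumerate}
\item Decide whether $t$ is open. If so, advance the reference schedule through slot $t$.
\item If $t$ is closed and all lags are zero, stay idle and \emph{restart}. Let $\Pi$ be a schedule, in slots after $t$ and with loads at most $9B$, of the remaining work of all released jobs. Start a new copy of $\mathcal M$ for the jobs released after $t$.
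\item Otherwise run every unfinished job that $\Pi$ or $\mathcal M$ selects for slot $t$. Also run $q$ jobs of positive lag, or all of them if there are fewer. Prefer those that the reference schedule ran in slot $t$. A job selected more than once is run once.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
At a restart the machine has no more work left on any job than the reference schedule has, so $\Pi$ exists by Lemma~\ref{lem:ref}. For a job $j$, consider the last restart at or before $d_j$, counting the start of the algorithm as one. If $j$ was released by then, it is already finished or $\Pi$ completes it. Otherwise $\mathcal M$ completes it. So all deadlines are met. In particular, a job of positive lag is still within its window. The load is at most $9B+19B+q$.

It remains to count the closed slots in which Step 3 is executed. At the end of each slot let
\[ \Phi=(\text{largest lag})+(\text{sum of the lags})/q . \]
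In an open slot with $R_t\le q$, no lag grows. In an open slot with $R_t>q$, at most $R_t-q$ lags grow, each by one, so $\Phi$ grows by at most $R_t/q$. In a closed slot where Step 3 is executed, either $q$ lags drop or all positive lags drop, so $\Phi$ drops by at least $1$. Since $\Phi$ starts at $0$ and is nonnegative, the number of active slots is at most
\[ |A|+\sum_{t:\,R_t>q}R_t/q . \]
The first term is at most $\OPT$ by Lemma~\ref{lem:count}. The second is always at most $P/q\le(B/q)\OPT$. For $q=(8+236i)B$ it is at most $2^{-i}\OPT$ by Lemma~\ref{lem:rare}.
\end{proof}

\section{A Matching Lower Bound}
\label{sec:lower}

We release groups of jobs whose lengths grow geometrically. To match the optimum at every deadline, an algorithm would have to run all the groups in its first few active slots.

\begin{theorem}\label{thm:lower}
Let $B\ge2$ and $c\ge1$ be integers. Every online algorithm with capacity $cB$ has ratio at least $1+2^{-6c-1}$. This holds for the expected active time of a randomized algorithm that always meets the deadlines, and even if an additive constant is allowed.
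\end{theorem}
\begin{proof}
Let $b=\lfloor B/2\rfloor\ge B/3$ and $K=6c$. For a large integer $u$ let $n_h=2^hu$. For $h=1,\dots,K$, group $h$ consists of $b$ jobs of length $n_h$ with window $[1,2n_h]$. The input $\mathcal I_K$ consists of all the groups. For $h<K$, the input $\mathcal I_h$ has one more job, with window $[2n_h+1,2n_K]$ and no slack.

To schedule $\mathcal I_h$ offline, run group $h$ in $[1,n_h]$ and every other group $h'$ in $[n_{h'}+1,2n_{h'}]$. The load is at most $2b$ up to slot $n_h$, zero in $[n_h+1,2n_h]$, and at most $b+1$ afterwards. So $\mathcal I_h$ is $B$-feasible and
\[ \OPT(\mathcal I_h)\le n_h+(2n_K-2n_h)\le2^{K+1}u . \]

Run the algorithm on $\mathcal I_K$, and let $N_h$ be its number of active slots in $[1,2n_h]$. Its first $n_1$ active slots lie in $[1,2n_1]$, and they hold at most $cBn_1\le Kbn_1/2$ units of work. Suppose the jobs of group $h$ receive on average $e_h$ of these units. Then $\sum_he_h\le Kn_1/2$. Some job of group $h$ needs at least $n_h-e_h$ further active slots by its deadline, so $N_h\ge n_1+n_h-e_h$. Therefore
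\[ \sum_h(N_h-n_h)\ge Kn_1/2=Ku , \]
and some $h$ has $\mathbb E[N_h]\ge n_h+u$.

On $\mathcal I_h$ the algorithm behaves the same way through slot $2n_h$. It must then be active in all the remaining $2n_K-2n_h$ slots. Its expected active time thus exceeds $\OPT(\mathcal I_h)$ by at least $u\ge2^{-K-1}\OPT(\mathcal I_h)$. Letting $u$ grow rules out an additive constant.
\end{proof}

\section{Energy That Depends on the Load}
\label{sec:energy}

Now let a slot of load $x$ cost $g(x)$. We assume that $g(0)=0$, and that on the positive integers $g$ is nonnegative, nondecreasing, unbounded and convex. The jump from $g(0)$ to $g(1)$ is arbitrary and models static power. There is no promise on the input, and $\OPT_g$ is the least cost of any schedule.

\begin{theorem}\label{thm:energy}
There is a deterministic online algorithm that meets all deadlines and whose loads $L_t$ satisfy $\sum_tg(\lceil L_t/175\rceil)\le14\,\OPT_g$.
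\end{theorem}

For $g(x)=\beta+x^\alpha$ with $\beta\ge0$ and $\alpha\ge1$ we have $g(L)\le175^\alpha g(\lceil L/175\rceil)$. So in this case the algorithm has a constant ratio with no augmentation.

\subsection{The Algorithm}

Let $B$ be the largest integer with $g(B)\le2g(1)$, and let $m_i=2^{i+1}B$ for $i\ge0$. An arriving job joins the first class $i$ that remains $m_i$-feasible when the job is added. Each class $i\ge1$ is run by its own copy of $\mathcal M$, with capacity $19m_i$.

Class $0$ is run as follows. Call its released and unfinished jobs \emph{pending}. Suppose fewer than $m_0$ jobs are pending and each can skip the current slot and still finish. Then we run none of them, and we restart $\mathcal M$ for future arrivals. In any other slot we run
\begin{itemize}
\item the unfinished jobs that were pending at the last restart,
\item the unfinished jobs selected by $\mathcal M$, and
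\item $m_0$ pending jobs, or all of them if there are fewer.
\end{itemize}
The first two items meet all deadlines, and the load of class $0$ is at most $21m_0$.

\subsection{Analysis of the Algorithm}

Fix an optimal schedule, with loads $f_t$ and set of active slots $O$. Let $S(x)=\sum_t(f_t-x)^+$, so that $w(T)\le x|T|+S(x)$ for all $T$ and $x$. Let $T_i$ be a largest set maximizing $w(T)-m_i|T|$.

\begin{lemma}\label{lem:heavy}
We have $m_i|T_i|\le2S(m_i/2)$. Every job $k$ in a class above $i$ has $|T_i\cap I_k|>s_k$.
\end{lemma}
\begin{proof}
The first claim follows from $m_i|T_i|\le w(T_i)\le(m_i/2)|T_i|+S(m_i/2)$.

For the second, let $w'$ be the forced work of $k$ together with the jobs in class $i$ when $k$ arrived. Let $T'$ maximize $w'(T)-m_i|T|$. The maximum is positive, but would not be without $k$, so $|T'\cap I_k|>s_k$. The function $w-w'$ is nondecreasing and $w'$ is supermodular. Hence
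\[ w(T_i\cup T')-w(T_i)\ge w'(T_i\cup T')-w'(T_i)\ge w'(T')-w'(T_i\cap T')\ge m_i|T'\setminus T_i| . \]
So $T_i\cup T'$ is also a maximizer, and $T'\subseteq T_i$.
\end{proof}

\begin{lemma}\label{lem:convex}
$\sum_t(\lceil L_t/175\rceil-x)^+\le S(x)$ for every integer $x\ge B$.
\end{lemma}
\begin{proof}
Choose $i$ with $x\le m_i/2<2x$. Let $N_t$ be the load of the classes above $i$, and let $U=\{t:N_t>2m_i\}$. Apply Lemma~\ref{lem:expand} to $T_i\cup U$ with $h=2$. For a job $k$ in a class above $i$, Lemma~\ref{lem:heavy} gives
\[ |T^+\cap I_k|\ge\min\{|I_k|,\ s_k+|U\cap I_k|\}. \]
So $k$ contributes at least $\min\{p_k,|U\cap I_k|\}$ to $w(T^+)$. This is at least the work it receives in $U$. Therefore
\[ \sum_{t\in U}N_t\le w(T^+)\le2m_i(|T_i|+|U|)+S(m_i/2), \]
and by Lemma~\ref{lem:heavy}, $\sum_t(N_t-2m_i)^+\le5S(m_i/2)\le5S(x)$.

Classes $0,\dots,i$ have total load at most $40m_i$, and $42m_i<168x$. So $\sum_t(L_t-168x)^+\le5S(x)$. Finally, if $\lceil L_t/175\rceil=x+y$ with $y\ge1$, then $L_t-168x>7x+175(y-1)\ge5y$.
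\end{proof}

\begin{lemma}\label{lem:static}
The algorithm has at most $6.5\sum_t\lceil f_t/B\rceil$ active slots.
\end{lemma}
\begin{proof}
For class $0$ we separate full and non-full slots, as in~\cite{CKM}. At most $P/m_0$ slots have $m_0$ or more pending jobs. Call the other slots in which class $0$ runs \emph{light}. Each light slot has a pending job $j$ that cannot skip it. Such a job is pending throughout $I_j$, so it runs in every light slot of $I_j$. Thus $I_j$ contains at most $p_j\le|O\cap I_j|$ light slots. A minimal cover by these windows shows that there are at most $2|O|$ light slots.

Every job $k$ outside class $0$ has $|I_k|=p_k+s_k\le|O\cap I_k|+|T_0\cap I_k|$. By a minimal cover again, these windows occupy at most $2|O|+2|T_0|$ slots. Lemma~\ref{lem:heavy} gives $|T_0|\le P/B$.

The total is at most $4|O|+2.5P/B$. Both $|O|$ and $P/B$ are at most $\sum_t\lceil f_t/B\rceil$.
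\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $\hat g(y)=g(\max\{y,B\})-g(B)$. Then $\hat g\le g$, and $g(y)\le2g(1)+\hat g(y)$. By convexity, $\hat g$ is a nonnegative combination of the functions $(y-x)^+$ with $x\ge B$. So Lemma~\ref{lem:convex} gives
\[ \sum_t\hat g(\lceil L_t/175\rceil)\le\sum_t\hat g(f_t)\le\OPT_g . \]
Since $g(B+1)>2g(1)$, convexity gives $g(y)\ge g(1)(1+(y-1)/B)$ for $y>B$. Hence $g(y)\ge g(1)\lceil y/B\rceil$ for all $y\ge0$. By Lemma~\ref{lem:static}, the term $2g(1)$ summed over our active slots is at most $13\,\OPT_g$.
\end{proof}

\section{Conclusion}

We showed that an online scheduler can come within a factor $1+\varepsilon$ of the optimal active time with capacity $\Theta(B\log(1/\varepsilon))$, and no less. For unit jobs, doubling the capacity removes the loss entirely. The same tools give a constant ratio when a convex cost of load is added to the static cost.

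Our bounds match only up to the constant in the exponent, and we have not determined the least capacity at which deadlines can be met at all. It would also be interesting to extend Theorem~\ref{thm:energy} to concave energy functions, or to all nondecreasing ones.

\end{document}
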